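\documentclass[letterpaper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,enumerate,natbib}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\allowdisplaybreaks
\newtheorem{assumption}{Assumption}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Id}{\mathbb{I}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm{d}}

\begin{document}

\title{\bf Average Effects in Binary Panels with $d$ Fixed Effects per Unit: Order $d+\log n$ Periods Are Necessary and Sufficient}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
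\noindent
We ask how long a binary choice panel must be before average effects can be estimated as well as if the fixed effects were known. Each of $n$ units is observed $T$ times and has $d$ coefficients of its own, which may depend on its covariates in any way. For logit and probit models with sub-Gaussian covariates, the answer is $T$ of order $d+\log n$. At that length our estimator has bias $O(e^{-cT})$, lies within $O_P((nT)^{-1/2})$ of the infeasible average, and has a standard normal $t$-statistic. The incidental parameters can therefore number a constant fraction of all observations, in which case no unit's coefficient vector is consistently estimable. The results cover means and second moments of the coefficients, common parameters, and probit treatment and marginal effects. A lower bound shows that neither $d$ nor $\log n$ can be dropped. The main step is a finite-sample theorem for fixed covariates, which transfers any estimator from the linear Gaussian model to the binary model.
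\end{abstract}

\noindent{\bf Keywords:} Incidental parameters, random coefficients, binary choice, higher-order bias correction, many regressors

\medskip
\noindent{\bf JEL classification code:} C14, C23, C25, C55

\section{Introduction}\label{sec:intro}

Panel data let a researcher give every unit its own response to every covariate. In a binary choice model, unit $i=1,\dots,n$ then has a coefficient vector $A_i\in\R^d$, and its outcome in period $t=1,\dots,T$ equals one with probability $F(X_{it}^\top A_i)$. The dependence of $A_i$ on $X_i=(X_{i1},\dots,X_{iT})$ is not modelled. The goal is an average effect $\mu_0=\E[\mu(X_i,A_i)]$. With $nd$ unknown coefficients and $nT$ binary observations, this is an incidental parameter problem \citep{NS48}. The basic question is how large $T$ must be for the problem to disappear. There are two obstacles.

\begin{enumerate}[(A)]
\item \textbf{Many units.} Averaging over $i$ reduces noise but not bias, so the bias must be pushed below $n^{-1/2}$. Corrections of fixed order do this when $T$ exceeds a power of $n$. The approximate operator inversion (AOI) estimator of \citet{BDPW26} corrects to infinite order, and in a model with a scalar effect its bias is shown to be exponentially small in $T$. This suggests that $T$ of order $\log n$ is enough. Their limit theorem, however, is scaled by a standard deviation for which no upper bound is available, and which reaches $10^8$ in their numerical work.

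\item \textbf{Many effects per unit.} Even for one unit, root-$T$ inference with a plug-in estimator generally requires $d^2\ll T$. When $d$ is proportional to $T$, the vector $A_i$ cannot be estimated consistently at all. \citet{BDPW26} draw attention to long panels with effects that are not consistently estimable, and give an example in which the bias can still be made to vanish.
\end{enumerate}

We show that the two obstacles can be overcome together, and that their costs add. For logit and probit models with sub-Gaussian covariates, the condition
\begin{equation}\label{eq:main}
T\ \ge\ C\,(d+\log n)
\end{equation}
yields an estimator $\widehat\mu$ with
\[
\widehat\mu-\frac1n\sum_{i=1}^n\mu(X_i,A_i)=O_P\big((nT)^{-1/2}\big).
\]
The targets include means and second moments of the coefficients, and probit average treatment and marginal effects. Common parameters are estimated at the rate $\sqrt{nT}$. Standard errors are the usual ones for a sample mean. We assume no sparsity of $A_i$ and no smoothness of its distribution. Condition \eqref{eq:main} is sharp up to the constant for this class of targets.

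One might have expected the costs to multiply. A single round of bias correction gains a power of $d/T$, and repeating it $\log n$ times on fresh data takes $d\log n$ periods. For some covariate designs $d\log n$ periods are indeed necessary. What makes \eqref{eq:main} possible is that, in generic designs, no small fraction of the periods holds much of the information about any direction of $A_i$. Theorem~\ref{thm:transfer} shows that if this holds for all sets of $q\ge d$ periods, then the bias can be reduced to order $e^{-q}$ while the variance stays of the same order as in a linear model.

\paragraph{Related literature.}
Fixed-order corrections for nonlinear panels include \citet{HN04}, \citet{DJ15} and \citet{BJW24}. AOI grew out of functional differencing \citep{B12} and its approximate version \citep{DW23}. For a scalar effect, \citet{CFHN13} and \citet{DDL21} give conditions under which identified sets shrink exponentially in $T$. The latter paper uses Chebyshev polynomials, as our lower bound does.

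The closest construction is that of \citet{BJNW26}. Following \citet{RLTV08}, they use von Mises expansions, indexed by rooted trees and evaluated on distinct observations, to obtain moments that are orthogonal to any given order $q$. With data that are i.i.d.\ within units, this gives a bias of order $T^{-(q+1)/2}$. Our estimator is of the same type, and we do not claim that idea. Our contribution is to bound its bias and variance when $q$ and $d$ are both proportional to $T$, conditionally on the covariates.

For a single regression, the barrier $d^2\ll T$ goes back to \citet{P88}. \citet{LSMDW24} move it to $d^{3/2}\ll T$ with the jackknife, and \citet{K22} treats $d\le T^a$, $a<1$, by an iterated bootstrap under Gaussian approximation conditions. In the proportional regime, \citet{SC19} and \citet{CLM24} exploit the distribution of covariates drawn independently of the coefficients. These results do not apply here. A fixed effect may depend on the realized covariates, and we need a bias below $n^{-1/2}$, where $n$ may be exponential in $T$.

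\paragraph{Roadmap.}
Section~\ref{sec:setup} states the model. Section~\ref{sec:transfer} describes the linear benchmark, and Section~\ref{sec:estimator} defines the estimator. Section~\ref{sec:theory} contains the main theorems. Section~\ref{sec:theta} treats common parameters, and Section~\ref{sec:conclusion} lists what remains open. Proofs are in the Appendix.

\section{Setup and motivating example}\label{sec:setup}

\subsection{Model, average effects, and examples}

We omit the unit index where possible. We write $|\cdot|$ for the Euclidean norm and $\|\cdot\|$ for the operator norm. The effect $A$ lies in a compact convex set $\cA\subset\R^d$. Given $X=x=(x_1,\dots,x_T)$ and $A=\alpha$, the outcomes $Y_1,\dots,Y_T\in\{0,1\}$ are independent, with
\begin{equation}\label{eq:model}
\mathbb P(Y_t=1\mid X=x,A=\alpha)=F(x_t^\top\alpha).
\end{equation}
We write $\E_\alpha$ for expectation under \eqref{eq:model} with $x$ held fixed.

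\begin{assumption}[Link]\label{ass:link}
The known function $F:\R\to(0,1)$ equals $a/b$, where $a$ and $b$ are entire functions that are real on $\R$, and $b>0$ on $\R$. For some $M\ge1$, we have $0<F'\le M$ and
$|a(z)|+|b(z)|\le M\exp\{M(\operatorname{Im}z)^2\}$ for all $z\in\CC$.
\end{assumption}

The probit link $\Phi$ satisfies this with $a=\Phi$ and $b=1$. The logit link $\Lambda$ satisfies it with $a(z)=e^{z-z^2}$ and $b(z)=(1+e^z)e^{-z^2}$. Clearing the poles of $\Lambda$ by reweighting is familiar from the measurement error literature \citep{HW01}.

\begin{example}[\textbf{Moments of the coefficients}]\label{ex:moments}
Let $\mu=z^\top\alpha$ with $|z|\le1$, or $\mu=\alpha^\top Q\alpha$ with $Q$ symmetric and $\|Q\|\le1$.
\end{example}

\begin{example}[\textbf{Choice probability at a given point}]\label{ex:point}
Let $\mu=F(z^\top\alpha)$, where $F\in\{\Lambda,\Phi\}$ and $|z|$ is bounded by a constant. This includes the target $\E[F(A_1+A_2)]$ of \citet{BDPW26}.
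\end{example}

\begin{example}[\textbf{Probit treatment and marginal effects}]\label{ex:probit}
Let $x_t^{(k)}$ be $x_t$ with its $j$-th coordinate set to $k\in\{0,1\}$. Let
\[
\mu=\frac1T\sum_{t=1}^T\big\{\Phi(\alpha^\top x_t^{(1)})-\Phi(\alpha^\top x_t^{(0)})\big\}
\qquad\text{or}\qquad
\mu=\frac{\alpha_j}T\sum_{t=1}^T\Phi'(x_t^\top\alpha).
\]
\end{example}

\subsection{Two designs with many coefficients}\label{subsec:designs}

Let $F\in\{\Lambda,\Phi\}$, let $\cA$ be the unit ball, and let $T/d$ be a large fixed integer. Write $\Sigma=\sum_tx_tx_t^\top$. In the \emph{block design}, $x_t$ is $\sqrt d$ times the $j$-th unit vector throughout the $j$-th block of $T/d$ periods. In the \emph{generic design}, $x_t$ consists of an intercept and $d-1$ independent random signs.

In both designs the eigenvalues of $\Sigma$ are of order $T$, and in neither is $A$ consistently estimable. Indeed, $F'^2/\{F(1-F)\}$ is bounded, so neighbouring points of $\{\pm c/\sqrt T\}^d$ give outcome distributions at squared Hellinger distance $O(c^2)$. By Assouad's lemma \citep[Section~2.7]{T09}, every estimator has $\sup_\alpha\E_\alpha|\widehat A-\alpha|^2\ge c'd/T$.

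For average effects the two designs are very different. The block design is a collection of short panels, and $\E|A|^2$ remains unidentified however large $T$ is (Remark~\ref{rmk:block}). In the generic design we estimate it with bias $O(e^{-cT})$. The quantity that separates the two is the \emph{leverage of order $q$},
\begin{equation}\label{eq:gamma}
\gamma_q(x)=\max_{|S|\le q}\ \max_{v\ne0}\ \frac{\sum_{t\in S}(x_t^\top v)^2}{\sum_{t=1}^T(x_t^\top v)^2},
\end{equation}
where $S$ ranges over sets of periods. The ordinary maximal leverage $\gamma_1$ is of order $d/T$ in both designs. But $\gamma_d$ eventually equals one in the block design, whereas it stays small in the generic design.

\section{Average effect estimation as a transfer problem}\label{sec:transfer}

Suppose for a moment that we observed $x_t^\top\alpha$ plus independent $\mathcal N(0,\sigma^2)$ errors. Least squares would give $\alpha+\sigma\Sigma^{-1/2}Z$, where $Z\sim\mathcal N(0,\Id_d)$. For a function $g:\R^d\to\R$, which may depend on $x$, define
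\begin{equation}\label{eq:m}
m(\alpha)=\E\,g(\alpha+\sigma\Sigma^{-1/2}Z),\qquad
\nu(\alpha)^2=\Var g(\alpha+\sigma\Sigma^{-1/2}Z).
\end{equation}
We consider any $g$ with $m^2+\nu^2\le B^2$ on $\cA$ for some known $B>0$. The function $m$ then extends to an entire function on $\CC^d$.

In this linear model, removing bias means solving $m=\mu(x,\cdot)$ for $g$. This is Gaussian deconvolution \citep{S89,AB12}, and it is explicit in our examples. For moments, take $g(y)=z^\top y$ or $g(y)=y^\top Qy-\sigma^2\operatorname{tr}(Q\Sigma^{-1})$. Next, put $s_z^2=\sigma^2z^\top\Sigma^{-1}z$. If $s_z<1$, then
\begin{equation}\label{eq:gprobit}
g(y)=\Phi\big(z^\top y/\sqrt{1-s_z^2}\big)\qquad\text{gives}\qquad m(\alpha)=\Phi(z^\top\alpha).
\end{equation}
Since $\Lambda(u)=\frac12+\int_0^\infty\sin(ru)/\sinh(\pi r)\,\dd r$, for any cutoff $\Omega\ge1$,
\begin{equation}\label{eq:glogit}
g(y)=\frac12+\int_0^\Omega e^{s_z^2r^2/2}\,\frac{\sin(rz^\top y)}{\sinh(\pi r)}\,\dd r
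\qquad\text{gives}\qquad|m(\alpha)-\Lambda(z^\top\alpha)|\le e^{-\pi\Omega}.
\end{equation}

The remaining task is the same for every target. We need a function of the \emph{binary} outcomes whose mean is extremely close to $m(\alpha)$ and whose variance is not much above $\nu(\alpha)^2$. The scale $\sigma$ will be a large constant that does not depend on $n$, $T$ or $d$.

\section{The estimator}\label{sec:estimator}

\subsection{Residuals and a preliminary estimate}

Define the residual and its expected slope, up to sign, by
\[
\psi(y,u)=y\,b(u)-a(u),\qquad\omega(u)=b(u)F'(u)=a'(u)-F(u)b'(u).
\]
Then $\E_\alpha\psi(Y_t,x_t^\top\alpha)=0$. Let $\cT_0$ contain the first $\lfloor T/2\rfloor$ periods and $\cT_1$ the rest. Put $J_h(\alpha)=\sum_{t\in\cT_h}\omega(x_t^\top\alpha)x_tx_t^\top$.

\begin{assumption}[Information]\label{ass:info}
$\Sigma$ is nonsingular, and $J_h(\alpha)\succeq\Sigma/M$ for $h=0,1$ and all $\alpha\in\cA$.
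\end{assumption}

The first half of the sample supplies a rough estimate and a Jacobian,
\begin{equation}\label{eq:pilot}
\widetilde\alpha=\arg\min_{\alpha\in\cA}\sum_{t\in\cT_0}\Big\{\int_0^{x_t^\top\alpha}F(u)\,\dd u-Y_t\,x_t^\top\alpha\Big\},\qquad\widetilde J=J_1(\widetilde\alpha).
\end{equation}
We do not need $\widetilde\alpha$ to be consistent.

\subsection{Definition of the estimator}

Give each period $t\in\cT_1$ a weight $\eps_t$. For $\eps$ near zero, let $\widehat\alpha(\eps)$ be the analytic solution, with $\widehat\alpha(0)=\widetilde\alpha$, of
\begin{equation}\label{eq:root}
\widetilde J\,\{\widehat\alpha(\eps)-\widetilde\alpha\}=\sum_{t\in\cT_1}\eps_t\,x_t\,\psi\big(Y_t,x_t^\top\widehat\alpha(\eps)\big).
\end{equation}
For a set $S$ of periods, write $\partial_S=\prod_{t\in S}\partial/\partial\eps_t$. The statistic of order $q$ is
\begin{equation}\label{eq:W}
W=\sum_{S\subset\cT_1,\ |S|\le q}\binom{q}{|S|}\ \partial_S\,m\big(\widehat\alpha(\eps)\big)\Big|_{\eps=0}.
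\end{equation}
For $q=1$ this is the usual one-step estimator. The estimating function $w(Y,x)$ is the point of $[-2Be^q,2Be^q]$ nearest to $W$, and the estimator is
\[
\widehat\mu=\frac1n\sum_{i=1}^nw(Y_i,X_i).
\]

\subsection{Interpretation as a bias correction of order $q$}

For a function $h$ that is analytic near $\eps=0$, write
\[
\langle h\rangle=\sum_S\partial_Sh(0).
\]
This is the sum of those Taylor coefficients in which no period is used twice.

Let $\alpha$ be the true effect. Put $\delta=\widetilde\alpha-\alpha$, $\psi_t(u)=\psi(Y_t,x_t^\top\alpha+u)$ and $m^\circ(z)=m(\alpha+z)-m(\alpha)$. With two scalar variables $s$ and $\tau$, consider
\begin{equation}\label{eq:Delta}
\Delta=\tau\delta+s\Big\{\Delta+\widetilde J^{-1}\sum_{t\in\cT_1}\eps_t\,x_t\,\psi_t(x_t^\top\Delta)\Big\}.
\end{equation}
This equation can be solved recursively in powers of $s$. The coefficient of $s^k$ in $m^\circ(\Delta)$ is entire in $\tau\delta$ and is a polynomial of degree at most $k$ in $\eps$. Define
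\[
V_{jk}=\big\langle\text{coefficient of }\tau^js^k\text{ in }m^\circ(\Delta)\big\rangle .
\]
Thus $V_{jk}$ has degree $j$ in the preliminary error $\delta$.

\begin{lemma}\label{lem:expansion}
We have $\E_\alpha[V_{0k}\mid\widetilde\alpha]=0$ for every $k\ge1$, and
\begin{equation}\label{eq:expansion}
W-m(\alpha)=\sum_{k=1}^qV_{0k}+\sum_{k=0}^q\ \sum_{j>q-k}(-1)^{q-k}\binom{j-1}{q-k}V_{jk}.
\end{equation}
\end{lemma}

Only terms of total order $j+k>q$ can therefore contribute to the bias.

\section{Asymptotic theory}\label{sec:theory}

\subsection{Bias and variance for fixed covariates}

Our main result holds in finite samples and involves no distribution for $X$ or $A$.

\begin{theorem}\label{thm:transfer}
Let Assumptions~\ref{ass:link} and~\ref{ass:info} hold. There is a constant $\sigma_0$, depending only on $M$, with the following property. If
\[
\sigma\ge\sigma_0,\qquad q\ge d,\qquad\gamma_q(x)\le\sigma^{-8},
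\]
then, for every $g$ as in Section~\ref{sec:transfer} and every $\alpha\in\cA$,
\begin{align*}
\big|\E_\alpha w(Y,x)-m(\alpha)\big|&\le3Be^{-q},\\
\big(\E_\alpha|w(Y,x)-m(\alpha)|^4\big)^{1/4}&\le\nu(\alpha)+3Be^{-q}.
\end{align*}
\end{theorem}

The leverage need only lie below a constant. It does not have to tend to zero. The bound on the variance does not increase with $q$.

The proof shows that the terms of \eqref{eq:expansion} decay geometrically in $j+k$. The difficulty is that a term of order $k$ is a sum over labelled trees, and the standard variance bound for $U$-statistics loses a factor $k!$. Such a bound is useful only up to $k\approx T/d$. Lemma~\ref{lem:tree} in the Appendix removes the factorial. It assigns each period at random to be pure noise, purely linear or purely nonlinear. It then eliminates the first two groups and arrives at a problem of the original form with much less noise, as in Newton's method. The resulting inequality depends on neither the dimension nor the order.

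\subsection{Rates of convergence}\label{subsec:rates}

From now on $T$, $d$ and the distribution of the data may vary with $n$.

\begin{assumption}[Sampling]\label{ass:sampling}
The triples $(Y_i,X_i,A_i)$ are i.i.d.\ over $i$, and $\cA=\{\alpha:|\alpha|\le L\}$ for a constant $L\ge2$. Conditionally on some unit-level variable, which may be trivial or may be $A_i$, the vectors $X_{i1},\dots,X_{iT}$ are independent and satisfy
\[
\E(v^\top X_{it})^2\ge1/L,\qquad\E\exp\{(v^\top X_{it})^2/L\}\le2\qquad\text{whenever }|v|=1.
\]
\end{assumption}

Intercepts and discrete covariates are allowed, and the indices $X_{it}^\top A_i$ need not be bounded. When the conditioning variable is trivial, the law of $A_i$ given $X_i$ can be any distribution on $\cA$.

\begin{lemma}\label{lem:design}
Let Assumption~\ref{ass:sampling} hold. There is a constant $R$, depending only on $L$, with the following property. For every $\sigma\ge1$ there are $c_1,c,C>0$ such that, if $d\le q:=\lfloor c_1T\rfloor$, then $X$ lies with probability at least $1-Ce^{-cT}$ in the set $\mathcal X_T$ of designs satisfying
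\[
\gamma_q(x)\le\sigma^{-8},\qquad\Sigma\preceq RT\,\Id_d,\qquad
\sum_{t\in\cT_h}\mathbf 1\{|x_t^\top\alpha|\le R\}\,x_tx_t^\top\succeq\frac TR\,\Id_d
\]
for $h=0,1$ and all $\alpha\in\cA$.
\end{lemma}

On $\mathcal X_T$, Assumption~\ref{ass:info} holds once $M$ is increased to at least $R^2/\min_{|u|\le R}\omega(u)$. This value does not involve $\sigma$. We can therefore fix $\sigma$ as a sufficiently large constant, depending only on the link and on $L$. We then take $q=\lfloor c_1T\rfloor$ and set $w(Y,x)=0$ for $x\notin\mathcal X_T$.

\begin{assumption}[Target]\label{ass:target}
For a constant $L_1\ge1$, we have $|\mu|\le L_1$. For each $x\in\mathcal X_T$ there is a function $g$, measurable jointly with $x$, such that
$|m(\alpha)-\mu(x,\alpha)|\le L_1e^{-T/L_1}$ and $\nu(\alpha)^2\le L_1/T$ on $\cA$.
\end{assumption}

We use this $g$ in the estimator, with $B=3L_1$.

\begin{lemma}\label{lem:examples}
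Examples~\ref{ex:moments}--\ref{ex:probit} satisfy Assumption~\ref{ass:target} for all $T$ above a constant, with $L_1$ independent of $d$ and $T$.
\end{lemma}

Let $\bar\mu=n^{-1}\sum_i\mu(X_i,A_i)$ be the average that one would compute if the effects were observed.

\begin{theorem}\label{thm:rate}
Let Assumptions~\ref{ass:link}, \ref{ass:sampling} and~\ref{ass:target} hold. There are $c,C>0$, depending only on the link, $L$ and $L_1$, such that for all $n\ge1$ and $T\ge Cd$,
\[
|\E\widehat\mu-\mu_0|\le Ce^{-cT},\qquad\E(\widehat\mu-\bar\mu)^2\le\frac C{nT}+Ce^{-cT}.
\]
In particular, $\E(\widehat\mu-\bar\mu)^2=O(1/(nT))$ under \eqref{eq:main} with a large enough constant.
\end{theorem}

\begin{remark}[Logit treatment effects]\label{rmk:logit}
The logit version of Example~\ref{ex:probit} is not covered when $d$ is proportional to $T$. The variance $s_z^2$ at $z=x_t^{(k)}$ then does not vanish, and the poles of $\Lambda$ obstruct deconvolution. The logit treatment effect is still consistently estimable under \eqref{eq:main}. Using \eqref{eq:glogit} with $\Omega=\sqrt{\log n}$ gives a root mean squared error of $O(e^{-\pi\sqrt{\log n}})$; see Appendix~\ref{app:rates}.
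\end{remark}

\subsection{Inference}

Let $\widehat s^{\,2}=n^{-1}\sum_i\{w(Y_i,X_i)-\widehat\mu\}^2$.

\begin{corollary}[Feasible inference]\label{cor:clt}
Under the assumptions of Theorem~\ref{thm:rate}, let $n\to\infty$, let \eqref{eq:main} hold with a large enough constant, and let $\Var\mu(X,A)$ be bounded away from zero. Then
\[
\sqrt n(\widehat\mu-\bar\mu)\xrightarrow{p}0,\qquad
\frac{\widehat s^{\,2}}{\Var\mu(X,A)}\xrightarrow{p}1,\qquad
\frac{\sqrt n(\widehat\mu-\mu_0)}{\widehat s}\xrightarrow{d}\mathcal N(0,1).
\]
\end{corollary}

To first order, nothing is lost by not observing the effects. Under \eqref{eq:main}, all $n$ designs lie in $\mathcal X_T$ with probability tending to one, so the corollary holds even if membership is never checked.

\subsection{Necessity of the panel length}

\begin{theorem}\label{thm:lower}
Let $F\in\{\Lambda,\Phi\}$, let $\cA$ contain the unit ball, let the first covariate equal one, and let $\mu=|\alpha|^2$. For every distribution of $X$, there are two distributions of $A$ given $X$ that generate the same law of $(Y,X)$ and whose values of $\mu_0$ differ by at least $16^{-T-2}$. If $T<d$, they can be chosen to differ by $1$.
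\end{theorem}

Every estimator has a root mean squared error of at least half this gap under one of the two distributions. An error that is uniformly $O(n^{-1/2})$ thus requires both $T\ge d$ and $T\ge(\log n)/6$ for large $n$. The target belongs to Example~\ref{ex:moments}, so Theorems~\ref{thm:rate} and~\ref{thm:lower} determine the required panel length up to a constant factor. Special targets, such as the mean of an observed outcome, can of course be estimated from shorter panels.

\begin{remark}[The role of the design]\label{rmk:block}
Consider the block design of Section~\ref{subsec:designs}. Draw the variables $\sqrt d\,A_j$ independently from either of the two scalar distributions in the proof of Theorem~\ref{thm:lower}, constructed for $T/d$ periods. The data have the same law in both cases, and the values of $\E|A|^2$ differ by at least $16^{-T/d-2}$. Root-$n$ estimation then needs order $d\log n$ periods. Hence $\gamma_q$ cannot be replaced by $\gamma_1$ in Theorem~\ref{thm:transfer}.
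\end{remark}

\section{Inference on common parameters}\label{sec:theta}

Suppose that the $j$-th coefficient is the same for all units, so that $A_{ij}=\theta_0$. Let $\widehat\theta$ be the estimator $\widehat\mu$ with $g(y)=y_j$. Corollary~\ref{cor:clt} does not apply, because $\mu(X,A)$ has zero variance, but the rate is now faster.

\begin{corollary}\label{cor:theta}
Let Assumptions~\ref{ass:link} and~\ref{ass:sampling} hold, and let \eqref{eq:main} hold with a large enough constant. Then $\E(\widehat\theta-\theta_0)^2=O(1/(nT))$ and, as $n\to\infty$,
\[
\sqrt n(\widehat\theta-\theta_0)/\widehat s\xrightarrow{d}\mathcal N(0,1).
\]
\end{corollary}

This is the rate that would be available if the other coefficients were known. We do not claim that the asymptotic variance of $\widehat\theta$ is minimal.

\section{Conclusion}\label{sec:conclusion}

In static logit and probit panels with sub-Gaussian covariates, the incidental parameter problem for the targets studied here disappears once $T$ exceeds a multiple of $d+\log n$. No smaller order suffices for all of them. In particular, the individual effects need not be consistently estimable.

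These results establish what is statistically possible. Our constants are far from practical values, and direct evaluation of \eqref{eq:W} takes time exponential in $T$, as does AOI with general covariates. The smallest admissible ratio $T/d$, a polynomial-time version, models with lagged outcomes, and the optimal rate in Remark~\ref{rmk:logit} are not settled here.

\appendix

\section{Proofs}

\subsection{Proof of Lemma~\ref{lem:expansion}}

In \eqref{eq:Delta}, $\eps_t$ and $\psi_t$ enter only through their product. Hence $V_{jk}$ is affine in each $\psi_t$, and its total degree in these functions is at most $k$. By independence, $\E_\alpha[V_{0k}\mid\widetilde\alpha]$ is obtained by replacing every $\psi_t$ by its mean. These means vanish at zero, so that $\Delta\equiv0$ solves the resulting equation when $\tau=0$. This proves the first claim.

When $\tau=1-s$, equation \eqref{eq:Delta} is \eqref{eq:root} for $\alpha+\Delta$ with weights $s\eps/(1-s)$. Let $U_l=\sum_{|S|=l}\partial_Sm(\widehat\alpha(\eps))|_{\eps=0}$. As formal power series in $s$,
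\[
\sum_lU_l\Big(\frac s{1-s}\Big)^l=m(\alpha)+\sum_ks^k\sum_j(1-s)^jV_{jk}.
\]
Each sum over $j$ converges locally uniformly in $s$. Divide by $1-s$ and take the coefficient of $s^q$. The left side gives $\sum_l\binom qlU_l=W$. On the right, terms with $k>q$ contribute nothing. For $k\le q$, the term $V_{0k}$ has weight one, and $V_{jk}$ with $j\ge1$ has weight $(-1)^{q-k}\binom{j-1}{q-k}$, which vanishes unless $j>q-k$. Since $V_{00}=0$, this is \eqref{eq:expansion}. \qed

\subsection{Proof of Theorem~\ref{thm:transfer}}

\subsubsection{Notation}

The construction is invariant under linear changes of the parameter, so in this subsection we take $\Sigma=\Id_d$. Constants $c,C,C_0,C_1$ depend only on $M$ here.

The letter $G$ denotes a standard complex Gaussian vector, whose real and imaginary parts have independent $\mathcal N(0,\frac12)$ coordinates. For an entire function $h(z)=\sum_{\mathbf l}h_{\mathbf l}z^{\mathbf l}$ of any number of variables, define the Fock norm \citep{B61} by
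\[
\|h\|_{[s]}^2=\E|h(sG)|^2=\sum_{\mathbf l}|h_{\mathbf l}|^2s^{2|\mathbf l|}\,\mathbf l!\,.
\]
We use five standard properties.
\begin{enumerate}[(F1)]
\item If $\Pi$ is a matrix with $s\|\Pi\|\le s'$, then $\|h(\Pi\,\cdot)\|_{[s]}\le\|h\|_{[s']}$. Indeed, $s'G$ has the law of $s\Pi G_1$ plus an independent circular Gaussian vector, and $|h|^2$ is subharmonic on complex lines.
\item $\E\|h(s_1G+\cdot)\|_{[s_2]}^2=\|h\|_{[s]}^2$, where $s^2=s_1^2+s_2^2$.
\item If the $\eta_t$ are independent and centred, with $\E|\eta_t|^2\le s^2$, then
$\E|\sum_S\partial_Sh(0)\prod_{t\in S}\eta_t|^2\le\|h\|_{[s]}^2$, because the products are orthogonal.
\item If $h$ is homogeneous of degree $j$, then $|h(z)|\le\|h\|_{[1]}|z|^j/\sqrt{j!}$, by the Cauchy--Schwarz inequality.
\item $\|m^\circ\|_{[\sigma]}=\nu(\alpha)$. Indeed, if $g(\alpha+\sigma Z)=\sum c_{\mathbf l}\mathrm{He}_{\mathbf l}(Z)$ is the Hermite expansion, then $m(\alpha+z)=\sum c_{\mathbf l}(z/\sigma)^{\mathbf l}$.
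\end{enumerate}

We also use two randomizations. The first is the usual selector argument in decoupling \citep{PG99}. The second is a variant of the device that \citet{OOS09} use to extract square-free terms.
\begin{enumerate}[(R1)]
\item Let $\Psi(r)$ be affine in each of its arguments $r_t$. Given $r$, let the $r_t^*$ be independent with means $r_t$. Then $\Psi(r)=\E[\Psi(r^*)\mid r]$, so replacing $r$ by $r^*$ cannot decrease the $L^2$ or $L^4$ norm.
\item Let the $\xi_t=2e^{\mathrm i\varphi_t}$ be independent, where $\varphi_t$ has density $(1+\cos\varphi)/(2\pi)$ on $[0,2\pi]$. Then $\E\xi_t=1$ and $\E\xi_t^l=0$ for $l\ge2$. Hence $\langle h\rangle=\E h(\xi)$ whenever $h$ is holomorphic near $\{\max_t|\eps_t|\le2\}$. This can be applied to any subset of the variables.
\end{enumerate}

\subsubsection{Auxiliary lemmas}

Let $I$ be a finite set, $H$ a complex $I\times I$ matrix, $f$ an entire function on $\CC^I$, and $r_t$, $t\in I$, entire functions on $\CC$. Let $v(\eps)$ be the analytic solution near zero, with $v(0)=0$, of
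\begin{equation}\label{eq:v}
v_t=\eps_t\,r_t\big((Hv)_t\big),\qquad t\in I.
\end{equation}
Define $\cW(f,H,r)=\langle f(v(\eps))\rangle$. This is a polynomial in the entries of $H$ and in finitely many Taylor coefficients of $f$ and $r$. It is affine in each $r_t$, because $\eps_t$ and $r_t$ enter only through their product.

\begin{lemma}\label{lem:tree}
Let $f$ and $H$ be nonrandom, with $\|H\|\le1/2$. Let the $r_t$ be independent random entire functions with $\E r_t(0)=0$ and $(\E\|r_t\|_{[2]}^2)^{1/2}\le10^{-10}$. Then
\[
\E|\cW(f,H,r)|^2\le\|f\|_{[1]}^2.
\]
\end{lemma}

\begin{proof}
Write $r_t(u)=\eta_t+\ell_tu+\chi_t(u)$, where $\chi_t(0)=\chi_t'(0)=0$. We prove the following claim for all $0<\kappa\le1/100$ at once, by induction on $|I|$. If the $r_t$ are independent, $\E\eta_t=0$, and
\begin{equation}\label{eq:hyp}
\|H\|\le1-\kappa,\quad\|\eta_t\|_{L^2}\le\kappa^5,\quad\|\ell_t\|_{L^2}\le\kappa^3,\quad
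\big(\E\|\chi_t\|_{[1+\kappa]}^2\big)^{1/2}\le1-\kappa,
\end{equation}
then $\E|\cW|^2\le\|f\|_{[\kappa]}^2$. The lemma follows with $\kappa=1/100$. For empty $I$ the claim is trivial.

\medskip\noindent\textbf{Step 1 (Random assignment).}
Put $p=\kappa/4$. Assign each $t$ independently to $I_0$, $I_1$ or $I_2$, with probabilities $p$, $p$ and $1-2p$. In these three cases replace $r_t(u)$ by
\[
\eta_t/p,\qquad\ell_tu/p,\qquad\chi_t^*(u):=\chi_t(u)/(1-2p),
\]
respectively. By (R1), it suffices to prove the bound for each fixed assignment. Note that
\begin{equation}\label{eq:chistar}
\big(\E\|\chi_t^*\|_{[1+\kappa]}^2\big)^{1/2}\le\frac{1-\kappa}{1-\kappa/2}\le1-\frac\kappa2 .
\end{equation}
If $I_0$ is empty, then $v\equiv0$ and $\cW=f(0)$, so the bound holds. Otherwise $|I_2|<|I|$. Below, vectors indexed by a subset of $I$ are padded with zeros.

\medskip\noindent\textbf{Step 2 (Eliminating $I_1$).}
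Since $\cW$ is affine in $\ell_t$, which is independent of the other inputs, $\E|\cW|^2$ depends on its law only through $\E\ell_t$ and $\E|\ell_t|^2$. We may thus replace $\ell_t$, for $t\in I_1$, by $\E\ell_t\pm\|\ell_t-\E\ell_t\|_{L^2}$ with an independent fair sign. Condition on these signs. Then $|\ell_t|\le\sqrt2\kappa^3$.

Let $D$ be diagonal, with entries $\eps_t\ell_t/p$ on $I_1$ and zero elsewhere. For $|\eps_t|\le2$ we have $\|D\|\le8\sqrt2\kappa^2\le\kappa/2$. Put $\Pi=(\Id-DH)^{-1}$ and $H'=H\Pi$. Then
\[
\|\Pi\|\le(1-\kappa/2)^{-1},\qquad\|H'\|\le1-\kappa/2 .
\]
Solving the equations \eqref{eq:v} for $t\in I_1$ gives $v=\Pi v'$, where $v'$ is the part of $v$ on $I_0\cup I_2$. The remaining system has the form \eqref{eq:v}, with $f(\Pi\,\cdot)$ and $H'$ in place of $f$ and $H$. Its value of $\cW$ is a polynomial in $\Pi$, and so it is holomorphic in $(\eps_t)_{t\in I_1}$ near the closed polydisc of radius two. By (R2) and Jensen's inequality, it suffices to prove the bound when these variables are fixed on that polydisc. From now on $\Pi$ and $H'$ are nonrandom.

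\medskip\noindent\textbf{Step 3 (Eliminating $I_0$).}
Let $H''$ be the $I_2\times I_2$ block of $H'$. For $y\in\CC^{I_0}$ and $u\in\CC^{I_2}$, define the entire function
\[
P(y,u)=\cW\Big(f\big(\Pi(y+\cdot)\big),\ H'',\ \big(\chi_t^*(u_t+\cdot)\big)_{t\in I_2}\Big),
\]
and put $h(y)=P(y,(H'y)_{I_2})$. On $I_0$ we have $v_t=\eps_t\eta_t/p$. The quantity to be bounded is therefore $\sum_{S\subset I_0}\partial_Sh(0)\prod_{t\in S}(\eta_t/p)$. We have $\|\eta_t/p\|_{L^2}\le4\kappa^4$, and the map $y\mapsto(y,(H'y)_{I_2})$ has norm at most $\sqrt2$. Apply (F3) and then (F1), conditionally on the $\chi_t^*$. The second moment is at most
\begin{equation}\label{eq:PG}
\E|P(sG',sG)|^2,\qquad s=6\kappa^4,
\end{equation}
where $G'$ and $G$ are independent standard complex Gaussian vectors.

\medskip\noindent\textbf{Step 4 (Induction).}
The functions $\widetilde r_t=\chi_t^*(sG_t+\cdot)$, $t\in I_2$, are independent, and $\E\widetilde r_t(0)=\E\chi_t^*(0)=0$. Decompose them into parts $\widetilde\eta_t$, $\widetilde\ell_t$ and $\widetilde\chi_t$ as before. Write $\chi_t^*(u)=\sum_{l\ge2}c_lu^l$, so that $\E\sum_l|c_l|^2l!\le1$ by \eqref{eq:chistar}. Then
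\begin{align*}
\E|\widetilde\eta_t|^2&=\E\sum_{l\ge2}s^{2l}|c_l|^2l!\le s^4\le(\kappa/2)^{10},\\
\E|\widetilde\ell_t|^2&=\E\sum_{l\ge2}l\,s^{2l-2}|c_l|^2l!\le2s^2\le(\kappa/2)^6,
\end{align*}
where the last inequalities use $\kappa\le1/100$. Since $(1+\kappa/2)^2+s^2\le(1+\kappa)^2$, (F2) and \eqref{eq:chistar} give $\E\|\widetilde\chi_t\|_{[1+\kappa/2]}^2\le(1-\kappa/2)^2$. Thus $(H'',\widetilde r)$ satisfies \eqref{eq:hyp} with $\kappa/2$, on the smaller set $I_2$.

Apply the induction hypothesis conditionally on $G'$. By (F1) and (F2), \eqref{eq:PG} is at most
\[
\E\big\|f\big(\Pi(sG'+\cdot)\big)\big\|_{[\kappa/2]}^2\le\|f\|_{[\kappa]}^2,
\]
because $\|\Pi\|(s^2+\kappa^2/4)^{1/2}\le\kappa$.
\end{proof}

The next lemma is the only place where the leverage condition is used. Recall that the unit sphere of $\R^d$ has a $\frac14$-net of at most $9^d$ points, and that the norm of a symmetric matrix is at most twice the largest absolute value of its quadratic form on this net \citep[Chapter~4]{V18}.

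\begin{lemma}\label{lem:matrix}
Let $q\ge d$ and $\gamma_q(x)\le\gamma\le1$.
\begin{enumerate}[(i)]
\item For $\zeta\in\R^T$, we have $\|\sum_t\zeta_tx_tx_t^\top\|\le\gamma\max_t|\zeta_t|+|\zeta|\sqrt{\gamma/q}$.
\item Let the $\zeta_t$ be independent centred complex random variables with $|\zeta_t|\le1$. For every $N\ge1$, the $L^{2N}$ norm of $\|\sum_t\zeta_tx_tx_t^\top\|$ is at most $C\sqrt{\gamma(1+N/q)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a unit vector $v$, the numbers $c_t=(x_t^\top v)^2$ sum to one. The $q$ largest sum to at most $\gamma$. Each of the others is thus at most $\gamma/q$, and their squares sum to at most $\gamma/q$. Splitting $\sum_t\zeta_tc_t$ into these two groups proves (i).

For (ii), treat the real and imaginary parts separately. For real $\zeta_t$, Hoeffding's inequality for the second group and a union bound over the net give
\[
\mathbb P\Big(\Big\|\sum_t\zeta_tx_tx_t^\top\Big\|>2\gamma+2z\Big)\le2\cdot9^d\exp\{-qz^2/(2\gamma)\},\qquad z>0.
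\]
The $L^{2N}$ norm is therefore at most $2\gamma+C\sqrt{\gamma(d+N)/q}$.
\end{proof}

\begin{lemma}\label{lem:V}
Let Assumptions~\ref{ass:link} and~\ref{ass:info} hold, with $\sigma\ge2$, $q\ge d$ and $\gamma_q(x)\le\sigma^{-8}$. Condition on a value of $\widetilde\alpha$ with $|\delta|^2\le20M^4q$. Then every $V_{jk}$ that appears in \eqref{eq:expansion} satisfies
\[
\|V_{jk}\|_{L^4}\le(C_0/\sigma)^{j+k}\,\nu(\alpha).
\]
\end{lemma}

\begin{proof}
Put $N=j+k\ge1$ and $\nu=\nu(\alpha)$. We have $\|\widetilde J^{-1}\|\le M$. By Cauchy's estimates, the first two derivatives of $a$ and $b$ are bounded on $\R$. So $\omega=a'-Fb'$ is bounded and Lipschitz.

\medskip\noindent\textbf{Step 1 (From fourth to second moments).}
$V_{jk}$ is a real multilinear polynomial of degree at most $k$ in the centred variables $Y_t-F(x_t^\top\alpha)\in[-1,1]$. By (R1), we may replace these by independent fair signs. For such a polynomial in signs, the $L^4$ norm is at most $3^{k/2}$ times the $L^2$ norm \citep{B70}. It remains to bound the latter.

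After this replacement, $|\psi_t(u)|\le2Me^{M|u|^2}$. Write $\psi_t(u)=\eta_t+\ell_tu+\chi_t(u)$ as before. Then
\[
\E\eta_t=0,\qquad|\eta_t|\le M,\qquad\E\ell_t=-\omega(x_t^\top\alpha),\qquad|\ell_t|\le C.
\]
Moreover $|\chi_t(u)|\le C|u|^2e^{M|u|^2}$, which implies
\begin{equation}\label{eq:chi}
\|\chi_t\|_{[s]}\le Cs^2\qquad\text{whenever }s^2\le1/(4M).
\end{equation}

\medskip\noindent\textbf{Step 2 (Random assignment).}
Put $p=\sigma^{-4}$ and $p_0=(1-p)/2\ge1/4$. Assign each $t\in\cT_1$ independently to $I_0$, $I_1$ or $I_2$, with probabilities $p_0$, $p_0$ and $p$. By (R1), we may replace $\psi_t(u)$ by $\eta_t/p_0$, $\ell_tu/p_0$ or $\chi_t(u)/p$, respectively. By (R2), we may then set $\eps_t=\xi_t$ on $I_1$, since the coefficient that defines $V_{jk}$ is a polynomial in $\eps$. Neither operation decreases the $L^2$ norm. Call the result $V^*$.

Let $\mathcal G$ be generated by the assignment, the $\xi_t$, and the signs on $I_1\cup I_2$. Define the $\mathcal G$-measurable quantities
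\[
K=\Id_d+\widetilde J^{-1}\sum_{t\in I_1}\frac{\xi_t\ell_t}{p_0}x_tx_t^\top,\qquad
\beta^2=p+\Big\|\sum_{t\in\cT_1}(\mathbf 1\{t\in I_2\}-p)\,x_tx_t^\top\Big\|.
\]
If $x_I$ is the matrix with rows $x_t^\top$, $t\in I$, then $\|x_{I_0}\|\le1$ and $\|x_{I_2}\|\le\beta$. Next,
\[
\widetilde JK=\{J_1(\widetilde\alpha)-J_1(\alpha)\}
+\sum_{t\in\cT_1}\Big\{\omega(x_t^\top\alpha)+\mathbf 1\{t\in I_1\}\frac{\xi_t\ell_t}{p_0}\Big\}x_tx_t^\top .
\]
By Lemma~\ref{lem:matrix}(i) and the bound on $|\delta|$, the first term has norm at most $C\sigma^{-4}$. The coefficients in the second term are independent, centred and bounded. Lemma~\ref{lem:matrix}(ii) shows that $\|K\|$ and $\beta^2$ both have $L^{2N}$ norm at most $C\sigma^{-4}\sqrt{1+N/q}$.

For a large constant $C_1$, to be fixed below, define the random radius $\varrho$ by
\begin{equation}\label{eq:rho}
1/\varrho=C_1\big(\|K\|+\beta^{3/2}p^{-1/2}+1/\sigma\big).
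\end{equation}
Since $\beta^2\ge p$, we have $\beta^{3/2}p^{-1/2}\le\beta^2p^{-3/4}=\sigma^3\beta^2$. It follows that
\begin{equation}\label{eq:rhomoment}
\|1/\varrho\|_{L^{2N}}\le(C/\sigma)\sqrt{1+N/q}.
\end{equation}

\medskip\noindent\textbf{Step 3 (Gaussian inputs).}
Condition on $\mathcal G$. Put $y_t=\eps_t\eta_t/p_0$ for $t\in I_0$. Equation \eqref{eq:Delta} has become
\[
\Delta=\Gamma+\Theta v,\qquad v_t=\eps_t\,\frac\beta p\,\chi_t(x_t^\top\Delta),\quad t\in I_2,
\]
where
\[
\Gamma=(\Id_d-sK)^{-1}\big(\tau\delta+s\widetilde J^{-1}x_{I_0}^\top y\big),\qquad
\Theta=\frac s\beta(\Id_d-sK)^{-1}\widetilde J^{-1}x_{I_2}^\top .
\]
Regard $\delta$ and $y$ as free complex variables, holding $K$ and $\widetilde J$ fixed. Let $\mathcal Q(s,\tau;\delta,y)=\langle m^\circ(\Delta)\rangle$, with the bracket taken over $I_2$ only. This is a polynomial in $\Theta$, in derivatives of $m^\circ$ at $\Gamma$, and in derivatives of the $\chi_t$ at $x_t^\top\Gamma$. It is thus holomorphic wherever $|s|\|K\|<1$.

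Let $P(\delta,y)$ be the coefficient of $\tau^js^k$ in $\mathcal Q$. It is a polynomial, homogeneous of degree $j$ in $\delta$, and
\[
V^*=\sum_{S\subset I_0}\partial_SP(\delta,0)\prod_{t\in S}\frac{\eta_t}{p_0},
\]
where the derivatives act on $y$. Apply (F3) in $y$, (F4) in $\delta$, and then Parseval's identity in $(s,\tau)$. If $C_1\ge2$, so that $\varrho\|K\|\le1/2$, we obtain
\begin{equation}\label{eq:cauchy}
\E\big[|V^*|^2\mid\mathcal G\big]\le\frac{|\delta|^{2j}}{j!}\,\varrho^{-2N}
\sup_{|s|=|\tau|=\varrho}\E\big[|\mathcal Q(s,\tau;G_1,4MG_2)|^2\mid\mathcal G\big],
\end{equation}
where $G_1$ and $G_2$ are independent standard complex Gaussian vectors.

\medskip\noindent\textbf{Step 4 (Applying Lemma~\ref{lem:tree}).}
We show that the supremum in \eqref{eq:cauchy} is at most $\nu^2$. Fix $|s|=|\tau|=\varrho$ and put $\lambda=10M^2\varrho$. Then $\|\Theta\|\le\lambda$, and $\Gamma$ is the image of $(G_1,G_2)$ under a matrix of norm at most $2\varrho(1+4M^2)\le\lambda$. Define
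\[
H=\frac{x_{I_2}\Theta}{2\lambda\beta},\qquad z=\frac\Gamma{2\lambda},\qquad u=\frac{x_{I_2}\Gamma}{2\lambda\beta}.
\]
Then $\|H\|\le1/2$, and
\[
\mathcal Q=\cW\big(m^\circ(2\lambda z+\Theta\,\cdot),\,H,\,r\big),\qquad
r_t=\frac\beta p\,\chi_t\big(2\lambda\beta(u_t+\cdot)\big).
\]
The right side is an entire function of $(z,u)$, and $(z,u)$ is the image of $(G_1,G_2)$ under a matrix of norm at most one. By (F1), we may replace $(z,u)$ by a standard complex Gaussian vector.

The $r_t$ are then independent of each other and of $z$. By (F2) and \eqref{eq:chi}, if $\lambda\beta\le c$, we have $\E r_t(0)=0$ and
\[
\big(\E\|r_t\|_{[2]}^2\big)^{1/2}=\frac\beta p\,\|\chi_t\|_{[2\sqrt5\lambda\beta]}\le C\lambda^2\beta^3/p .
\]
Since $\beta\ge p$, definition \eqref{eq:rho} gives
\[
\lambda\beta\le\lambda\beta^{3/2}p^{-1/2}\le10M^2/C_1,\qquad\lambda\le10M^2\sigma/C_1 .
\]
Fix $C_1$ so large that $\lambda\beta\le c$, that the bound on $r_t$ is at most $10^{-10}$, and that $3\lambda\le\sigma$. Apply Lemma~\ref{lem:tree} conditionally on $z$, and then use (F1), (F2) and (F5). This gives
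\[
\E\big[|\mathcal Q|^2\mid\mathcal G\big]\le\E\big[\|m^\circ(2\lambda z+\Theta\,\cdot)\|_{[1]}^2\mid\mathcal G\big]\le\|m^\circ\|_{[3\lambda]}^2\le\nu^2 .
\]

\medskip\noindent\textbf{Step 5 (Collecting the bounds).}
By Step~1, \eqref{eq:rhomoment} and \eqref{eq:cauchy},
\[
\|V_{jk}\|_{L^4}\le\nu\,(C/\sigma)^N(1+N/q)^{N/2}\,\frac{q^{j/2}}{\sqrt{j!}} .
\]
If $j=0$ and $k\le q$, then $1+N/q\le2$, and the claim follows. In the remaining terms $k\le q<N$. There $1+N/q\le2N/q$, and
\[
\Big(\frac Nq\Big)^N\frac{q^j}{j!}=\Big(\frac Nq\Big)^k\frac{N^j}{j!}\le\Big(\frac Nq\Big)^qe^N\le e^{2N}.
\qedhere
\]
\end{proof}

\subsubsection{Completion of the proof}

Let $\mathcal P$ be the event $|\delta|^2\le20M^4q$. Since $F'\ge\omega/M$, the Hessian of the criterion in \eqref{eq:pilot} is at least $M^{-2}\Id_d$ on $\cA$. The first-order condition on the convex set $\cA$ therefore gives
\[
|\delta|\le M^2\Big|\sum_{t\in\cT_0}x_t\{Y_t-F(x_t^\top\alpha)\}\Big| .
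\]
By Hoeffding's inequality and a $\frac12$-net of at most $5^d$ points, the norm of this sum exceeds $2\sqrt{5q}$ with probability at most $5^de^{-10q}$. Hence $\mathcal P$ fails with probability at most $e^{-8q}$.

Put $\vartheta=2C_0/\sigma$, and choose $\sigma_0\ge2$ so that $\vartheta\le1/8$. Condition on a value of $\widetilde\alpha$ in $\mathcal P$. The binomial coefficients in \eqref{eq:expansion} are at most $2^{j+k}$. By Lemma~\ref{lem:V}, the double sum in \eqref{eq:expansion} has $L^4$ norm at most
\[
\nu\sum_{N>q}(q+1)\vartheta^N\le2\vartheta(2\vartheta)^q\nu\le e^{-q}\nu .
\]
The single sum is centred and has $L^4$ norm at most $2\vartheta\nu$. Thus, conditionally on $\widetilde\alpha$,
\begin{equation}\label{eq:three}
|\E_\alpha W-m(\alpha)|\le e^{-q}\nu,\qquad\|W-m(\alpha)\|_{L^4}\le\nu,\qquad\|W-m(\alpha)-V_{01}\|_{L^4}\le6\vartheta^2\nu .
\end{equation}

It remains to account for the truncation. Since $|m(\alpha)|\le B$, both $|w-m(\alpha)|$ and $|w-W|$ are at most $|W-m(\alpha)|$. Also, $w\ne W$ implies $|W-m(\alpha)|\ge Be^q$. Hence $|w-W|\le|W-m(\alpha)|^2/(Be^q)$. As $\nu\le B$, on $\mathcal P$ we have
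\begin{equation}\label{eq:clip}
\|w-W\|_{L^2}\le Be^{-q}.
\end{equation}
Off $\mathcal P$, we use $|w-m(\alpha)|\le3Be^q$. This event contributes at most $3Be^{-7q}$ to the bias and at most $3Be^{-q}$ to the $L^4$ norm. Adding the contributions proves both inequalities. \qed

\subsection{Proofs of the results on rates and inference}\label{app:rates}

\begin{proof}[Proof of Lemma~\ref{lem:design}]
Condition on the unit-level variable. Each half of the sample has at least $T/3$ periods, and $1/L\le\E(v^\top X_t)^2\le L$ for unit vectors $v$. Apply Bernstein's inequality for sub-exponential variables \citep[Chapter~2]{V18} on the $\frac14$-net. If $d\le cT$, then with probability at least $1-Ce^{-cT}$ the Gram matrix of each half is within $T/(12L)$ of its mean. In that case
\begin{equation}\label{eq:gram}
\sum_{t\in\cT_h}X_tX_t^\top\succeq\frac T{4L}\Id_d\quad(h=0,1),\qquad\Sigma\preceq2LT\,\Id_d .
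\end{equation}

Let $0<\kappa<1$ and $k=\lfloor\kappa T\rfloor\ge d$. For $|S|=k$ and $|v|=1$, Markov's inequality gives $\mathbb P(\sum_{t\in S}(v^\top X_t)^2>y)\le2^ke^{-y/L}$. There are at most $(eT/k)^k$ such sets. A union bound over them and over the net gives probability at most $(18e/\kappa)^{\kappa T}e^{-y/L}$. Thus, with probability at least $1-e^{-\kappa T}$,
\begin{equation}\label{eq:subsets}
\max_{|S|\le\kappa T}\Big\|\sum_{t\in S}X_tX_t^\top\Big\|\le T\phi(\kappa),\qquad\phi(\kappa)=2L\kappa\{1+\log(18e/\kappa)\}.
\end{equation}
Note that $\phi(\kappa)\to0$ as $\kappa\to0$.

Fix $\kappa_0$ with $\phi(\kappa_0)\le1/(8L)$, and put $R=\max\{8L,(2L^3/\kappa_0)^{1/2}\}$. For every $\alpha\in\cA$, \eqref{eq:gram} gives $\sum_t(X_t^\top\alpha)^2\le2L^3T$. So at most $\kappa_0T$ periods have $|X_t^\top\alpha|>R$. By \eqref{eq:subsets}, removing them leaves a Gram matrix of at least $T\Id_d/(8L)$ in each half.

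Finally, choose $c_1\le\min\{c,\kappa_0\}$ with $4L\phi(c_1)\le\sigma^{-8}$. Then \eqref{eq:gram} and \eqref{eq:subsets} with $\kappa=c_1$ give $\gamma_q\le\sigma^{-8}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:examples}]
All the targets are bounded. On $\mathcal X_T$ we have $\|\Sigma^{-1}\|\le R/T$, so the Gaussian Poincar\'e inequality gives
\[
\nu(\alpha)^2\le\frac{\sigma^2R}T\,\E|\nabla g(\alpha+\sigma\Sigma^{-1/2}Z)|^2 .
\]
Since $d\le T$, we also have $\E|\alpha+\sigma\Sigma^{-1/2}Z|^2\le C$. For the variance condition it is thus enough to show that $|\nabla g(y)|\le C(1+|y|)$. This is immediate in Example~\ref{ex:moments}, where $m=\mu$.

In Example~\ref{ex:point}, we have $s_z^2\le C_2/T$ for a constant $C_2$. For the probit, use \eqref{eq:gprobit}. For the logit, use \eqref{eq:glogit} with $\Omega=\pi T/C_2$. The approximation error is then exponentially small in $T$, and
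\[
|\nabla g|\le|z|\int_0^\infty\frac{re^{\pi r/2}}{\sinh(\pi r)}\,\dd r\le C .
\]

In Example~\ref{ex:probit}, note that $|x_t|^2\le\|\Sigma\|\gamma_1(x)\le RT\sigma^{-8}$. For $z\in\{x_t,x_t^{(0)},x_t^{(1)}\}$ this gives
\[
s_z^2\le R^2\sigma^{-6}+\sigma^2R/T\le1/2
\]
when $\sigma$, and then $T$, are large enough. Each of the three corresponding $T\times d$ covariate matrices has norm at most $(\sqrt R+1)\sqrt T$. An average of its rows with bounded coefficients therefore has bounded length.

For the treatment effect, average \eqref{eq:gprobit} over $z=x_t^{(1)}$ and over $z=x_t^{(0)}$, and subtract. Then $m=\mu$, and the gradient is bounded by the preceding observation. For the marginal effect, differentiate \eqref{eq:gprobit} with respect to $z_j$ at $z=x_t$. With $k_t=(1-s_{x_t}^2)^{-1/2}\le\sqrt2$, we find that $m=\mu$ for
\[
g(y)=\frac1T\sum_t\big\{k_ty_j+k_t^3\sigma^2(\Sigma^{-1}x_t)_j\,x_t^\top y\big\}\,\Phi'(k_tx_t^\top y).
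\]
As $\sigma^2|\Sigma^{-1}x_t|\le C$, the same observation gives $|\nabla g(y)|\le C(1+|y_j|)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rate}]
Let $D=w(Y,X)-\mu(X,A)$. For $T\ge d/c_1$ we have $q\ge d$. When $X\in\mathcal X_T$, apply Theorem~\ref{thm:transfer} conditionally on $(X,A)$, and use Assumption~\ref{ass:target}. The event $X\notin\mathcal X_T$ has probability at most $Ce^{-cT}$, and $|D|\le L_1$ on it. Hence
\begin{equation}\label{eq:D}
|\E D|\le Ce^{-cT},\qquad\|D\|_{L^4}\le C/\sqrt T .
\end{equation}
The difference $\widehat\mu-\bar\mu$ is the mean of $n$ independent copies of $D$, which gives both bounds. Under \eqref{eq:main} with a large constant, $nTe^{-cT}$ is bounded and tends to zero as $n\to\infty$.
\end{proof}

\begin{proof}[Proof of the rate in Remark~\ref{rmk:logit}]
Average \eqref{eq:glogit} over $z=x_t^{(1)}$ and over $z=x_t^{(0)}$, and subtract. Since $s_z^2\le1/2$, the argument for Lemma~\ref{lem:examples} gives $|\nabla g|\le Ce^{\Omega^2/4}=Cn^{1/4}$, while $|m-\mu|\le2e^{-\pi\Omega}$. Take $B=Cn^{1/4}$. The proof of Theorem~\ref{thm:rate} then bounds the root mean squared error by $C(e^{-\pi\Omega}+n^{1/4}e^{-cT}+n^{-1/4})$. The first term dominates under \eqref{eq:main}.
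\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:clt}]
Condition \eqref{eq:main} forces $T\to\infty$, so the first claim follows from Theorem~\ref{thm:rate}. By \eqref{eq:D}, the ratio $\Var w(Y,X)/\Var\mu(X,A)$ tends to one, and $w(Y,X)$ has bounded kurtosis. Lyapunov's theorem gives $\sqrt n(\widehat\mu-\E\widehat\mu)/(\Var w)^{1/2}\to_d\mathcal N(0,1)$. Chebyshev's inequality gives $\widehat s^{\,2}/\Var w\to_p1$. Finally, $\sqrt n|\E\widehat\mu-\mu_0|\to0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lower}}

If $T<d$, compare $A=0$ with a unit vector $A$ that is orthogonal to $X_1,\dots,X_T$ and chosen measurably in $X$. The outcome laws agree, and $|A|^2$ differs by one.

For the first claim, let $y(s)=F^{-1}(\frac12+s)$. Then $y(0)=0$ and $y'=1/F'(y)$. The right side equals $2+2\cosh y$ for the logit and $\sqrt{2\pi}e^{y^2/2}$ for the probit. In both cases its Taylor coefficients dominate those of $1+y^2$. So the coefficients of $y(s)$ are nonnegative and dominate those of $\tan s$. By induction from $\tan'=1+\tan^2$, the coefficient of $s^{2l+1}$ is at least $3^{-l}$. Since $y$ is analytic on $[0,\frac12)$, Pringsheim's theorem shows that its series converges for $|s|<\frac12$.

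Put $r=0.23<F(1)-\frac12$, and let $N\in\{T+1,T+2\}$ be even. The function $h(z)=y(rz)^2$ has nonnegative Taylor coefficients, and that of $z^N$ is at least $r^N3^{1-N/2}$.

Let $Z^+$ and $Z^-$ equal $\cos(\pi l/N)$, where $l$ is uniform on the even and on the odd elements of $\{0,\dots,2N-1\}$, respectively. For the Chebyshev polynomial of degree $k$, the mean at $Z^+$ minus the mean at $Z^-$ equals $2$ if $k$ is an odd multiple of $N$, and equals $0$ otherwise. In particular, $Z^+$ and $Z^-$ have the same moments up to order $T$. Every power of $z$ is a nonnegative combination of Chebyshev polynomials, and in $z^N$ the one of degree $N$ has coefficient $2^{1-N}$. Therefore
\[
\E h(Z^+)-\E h(Z^-)\ge2^{2-N}r^N3^{1-N/2}=12\Big(\frac r{2\sqrt3}\Big)^N\ge16^{-T-2}.
\]

Take $A^\pm=(y(rZ^\pm),0,\dots,0)$, independent of $X$. Then $|A^\pm|^2=h(Z^\pm)\le1$. Given $Z^\pm$, the outcomes are independent with success probability $\frac12+rZ^\pm$. Each outcome probability is thus a polynomial of degree at most $T$ in $Z^\pm$, and the two laws of $(Y,X)$ coincide. \qed

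\subsection{Proof of Corollary~\ref{cor:theta}}

Here $\bar\mu=\theta_0$, so the rate follows from Theorem~\ref{thm:rate}. For the limit law, we show that $\Var w(Y,X)\ge c/T$ for large $T$.

Condition on $X=x\in\mathcal X_T$, on $A=\alpha$, and on a preliminary estimate in the event $\mathcal P$. With $e_j$ the $j$-th unit vector,
\[
V_{01}=e_j^\top\widetilde J^{-1}\sum_{t\in\cT_1}x_t\,b(x_t^\top\alpha)\{Y_t-F(x_t^\top\alpha)\}.
\]
The function $b^2F(1-F)$ is bounded away from zero on $[-R,R]$, and $\|\widetilde J\|\le M^2RT$. By the definition of $\mathcal X_T$, it follows that $\|V_{01}\|_{L^2}\ge c_2/\sqrt T$, where $c_2>0$ does not depend on $\sigma$.

Next, $\nu\le\sigma\sqrt{R/T}$. The last inequality in \eqref{eq:three} therefore gives
\[
\|W-\theta_0-V_{01}\|_{L^2}\le\frac{24C_0^2}{\sigma}\sqrt{\frac RT}\le\frac{c_2}{2\sqrt T}
\]
for $\sigma$ large enough. Together with \eqref{eq:clip}, this yields $\|w-\theta_0\|_{L^2}\ge c_2/(3\sqrt T)$ for large $T$. The conditioning event has probability tending to one, and the bias is $O(e^{-cT})$. Hence $\Var w(Y,X)\ge c/T$.

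By \eqref{eq:D}, the kurtosis of $w(Y,X)$ is then bounded, and $\sqrt n|\E\widehat\theta-\theta_0|/(\Var w)^{1/2}\le C\sqrt{nT}e^{-cT}\to0$. The result follows as in the proof of Corollary~\ref{cor:clt}. \qed

\end{document}
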